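\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[text={425pt,650pt},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\gam}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Discounted equations in ergodic media]
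{Discounted Hamilton--Jacobi equations\\ in stationary ergodic media:\\ a classification of the non-convex cases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Non-convex Hamilton--Jacobi equations; Discounted approximation; Stochastic homogenization; Quasi-convexity}
\subjclass[2020]{35B27, 35B40, 35F21, 49L25}

\begin{abstract}
We determine all continuous, coercive Hamiltonians $H(p)$ on $\R^n$, $n\ge3$, for which the discounted approximation of the effective Hamiltonian converges for every stationary ergodic potential. They are the Hamiltonians made of nested quasi-convex and quasi-concave layers whose ranges shrink inward. For every other Hamiltonian, convergence and homogenization fail for potentials of arbitrarily small oscillation. In particular, if $H$ has a single minimum point, quasi-convexity is necessary as well as sufficient. We assume neither smoothness, nor symmetry, nor the presence of a saddle point.
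\end{abstract}

\maketitle

\section{Introduction}

Let $H\in C(\R^n)$ be coercive, let $V:\R^n\to\R$ be bounded and uniformly continuous, and fix $P\in\R^n$. For $\ep>0$, the \emph{discounted problem}
\begin{equation}\label{de}
\ep u^\ep+H(P+Du^\ep)-V(x)=0\qquad\text{in }\R^n \tag{${\rm D}_\ep$}
\end{equation}
has a unique bounded viscosity solution. Its formal limit as $\ep\to0$ is the \emph{ergodic problem}
\begin{equation}\label{e}
H(P+Du)-V(x)=\ol H_V(P)\qquad\text{in }\R^n. \tag{E}
\end{equation}
We want to know how much convexity this passage to the limit requires.

If $V$ is periodic, then \eqref{e} has a periodic solution for exactly one constant $\ol H_V(P)$, and
\begin{equation}\label{lim}
-\ep u^\ep(0)\to\ol H_V(P)\qquad\text{as }\ep\to0
\end{equation}
for any coercive $H$ \cite{LPV}. The shape of $H$ matters at the next order. The functions $u^\ep+\ol H_V(P)/\ep$ converge for convex Hamiltonians \cite{DFIZ}, but not for all coercive Hamiltonians $H(x,p)$ \cite{Z2}. Gomes, Mitake and Tran \cite{GMT} obtained the first non-convex convergence results. They treated strictly quasi-convex Hamiltonians and, for $n=1$, Hamiltonians with several wells, which a potential of small oscillation cannot couple. They left open how to separate the wells in higher dimensions.

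If $V$ is a stationary ergodic random field, then \eqref{lim} itself is in question. Its almost sure validity for all $P$ is called regular homogenizability, and it implies the homogenization of $u_t+H(Du)-V(x/\ep)=0$ (see \cite{AS,Gao2}). Homogenization was proved for convex Hamiltonians in \cite{RT,So} and for quasi-convex ones in \cite{AS}. For $n=1$, coercivity suffices \cite{ATY2,Gao1}. In higher dimensions, Armstrong, Tran and Yu \cite{ATY1} handled the double well $(|p|^2-1)^2$. Their result was extended by Qian, Tran and Yu \cite{QTY} and by Gao \cite{Gao2} to finite min--max combinations of quasi-convex and quasi-concave functions with ordered critical values. In the opposite direction, Ziliotto \cite{Z1} found a Hamiltonian that does not homogenize, and Feldman and Souganidis \cite{FS} showed that any strict saddle point of $H$ produces such an example. These results do not decide the general case. A continuous Hamiltonian may have no strict saddle point and still lie far outside the classes in \cite{QTY,Gao2}.

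In this paper, we give a necessary and sufficient condition on $H$ for \eqref{lim} to hold in every stationary ergodic medium, in any dimension $n\ge3$. It shows that the two models studied in \cite{GMT}, the quasi-convex Hamiltonian and the double well, already display everything that is possible: the only admissible Hamiltonians arise by iterating the step from the first to the second. It also shows that restricting the oscillation of $V$ does not enlarge the class. Our results concern \eqref{lim}; we do not study the next-order term.

The classification, Theorem \ref{thm:main}, is stated in Section \ref{sec:main}. Section \ref{sec:bar} collects the comparison arguments that we need, and Section \ref{sec:suff} proves sufficiency by developing ideas from \cite{ATY1,QTY,Gao2}. The main contribution is necessity, which takes three steps. In Section \ref{sec:sparse}, we show that convergence prevents potentials of small support from moving the effective Hamiltonian in two opposite directions. In Section \ref{sec:convex}, we deduce that each well of $H$ has a convex outer boundary. In Section \ref{sec:tubes}, we apply this to the effective Hamiltonians of arrays of thin tubes and obtain the ordering of the layers.

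\section{Assumptions and main results}\label{sec:main}

We work under the following hypotheses.
\begin{itemize}
\item[(A1)] $H\in C(\R^n)$ and $H(p)\to+\infty$ as $|p|\to\infty$.
\item[(A2)] $(\tau_y)_{y\in\R^n}$ is a measurable, measure-preserving, ergodic action of $\R^n$ on a probability space $\Omega$. The function $V:\R^n\times\Omega\to\R$ is bounded and measurable, it is uniformly continuous in $x$ uniformly in $\om$, and $V(x+y,\om)=V(x,\tau_y\om)$.
\end{itemize}
A function $V$ as in (A2) is called a \emph{potential}, and $u^\ep(\cdot,\om)$ denotes the corresponding solution of \eqref{de}. A function is \emph{quasi-convex} if its sublevel sets are convex. A \emph{convex body} is a compact convex set with nonempty interior.

We call $H$ \emph{layered} if it has the following property.
\begin{itemize}
\item[(A3)] Let $F=H$ or $F=-H$, let $c\in\R$, and let $K$ be the closed convex hull of a bounded connected component of $\{F<c\}$. Then there is a quasi-convex $G\in C(K)$ such that
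\[
G=c\ \text{ on }\partial K,\qquad G\le F\ \text{ in }K,\qquad G=F\ \text{ in }\{G>\min\nolimits_KG\}.
\]
\end{itemize}
In words, $F$ is quasi-convex on $K$ except for bumps that stand on its flat bottom.

\begin{thm}\label{thm:main}
Let $n\ge3$ and assume {\rm(A1)}. The following statements are equivalent.
\begin{itemize}
\item[(i)] For every potential $V$ and every $P\in\R^n$, $\ep u^\ep(0,\om)$ converges almost surely to a constant as $\ep\to0$.
\item[(ii)] There is $\theta>0$ such that, for every Lipschitz potential with $0\le V\le\theta$ and every $P\in\R^n$, $\ep u^\ep(0,\cdot)$ converges in law as $\ep\to0$.
\item[(iii)] $H$ is layered.
\end{itemize}
The implication {\rm(iii)}$\Rightarrow${\rm(i)} holds for all $n\ge1$.
\end{thm}

For most Hamiltonians, the theorem reduces to a converse of the quasi-convex homogenization theorem of \cite{AS}.

\begin{cor}\label{cor:qc}
Let $n\ge3$ and assume {\rm(A1)}. Suppose that $\{H>\min H\}$ is connected, as is the case when $H$ has finitely many minimum points. Then {\rm(i)} holds if and only if $H$ is quasi-convex.
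\end{cor}

\begin{rem}
To build layered Hamiltonians, start from a quasi-convex function with a flat bottom and raise finitely many disjoint quasi-concave bumps on that bottom. In the flat top of each bump, dig disjoint quasi-convex wells that are no deeper than the bump is high, and continue in the same way.

If $H(p)=\varphi(|p|)$ with $\varphi$ piecewise strictly monotone, (A3) says that the local minima of $\varphi$ do not increase with the radius and its local maxima do not decrease. This is the sufficient condition of \cite{QTY}. Thus, for $n\geq 3$, it cannot be dropped, contrary to a conjecture made there.
\end{rem}

\begin{rem}
By Corollary \ref{cor:qc}, a coercive Hamiltonian that is positively homogeneous of degree one satisfies (i) in dimension $n\ge3$ only if it is convex. Under a finite range of dependence, such Hamiltonians homogenize without convexity \cite{AC,FS}. The potentials that we construct have long-range correlations.
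\end{rem}

\begin{rem}
For $n=1$, (i) always holds \cite{ATY2}. We do not obtain a classification for $n=2$.
\end{rem}

\section{Barriers and periodic potentials}\label{sec:bar}

The substitution
\begin{equation}\label{dual}
\big(H(p),\,V,\,P,\,u^\ep\big)\longmapsto\big(-H(-p),\,-V,\,-P,\,-u^\ep\big)
\end{equation}
preserves \eqref{de} and exchanges subsolutions with supersolutions. It also preserves (i), (ii) and (A3). To use this \emph{duality} freely, we assume in all the lemmas and propositions below only that
\begin{itemize}
\item[(A1$'$)] $H$ or $-H$ satisfies (A1).
\end{itemize}

Comparison with constants gives
\begin{equation}\label{triv}
H(P)-\sup V\le-\ep u^\ep\le H(P)-\inf V.
\end{equation}
Hence, the Lipschitz constant of $u^\ep$ depends only on $H$, $P$ and $\sup|V|$. By ergodicity, the quantities
\[
\ol H{}^-_V(P)=\liminf_{\ep\to0}\,(-\ep u^\ep(0,\om)),\qquad
\ol H{}^+_V(P)=\limsup_{\ep\to0}\,(-\ep u^\ep(0,\om))
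\]
are almost surely constant. So are $\inf_xV(x,\om)$ and $\sup_xV(x,\om)$, which we denote by $\inf V$ and $\sup V$. We write $B_r$ for the open ball of radius $r$ about the origin.

\subsection{Two comparison lemmas}

\begin{lem}\label{lem:loc}
Given $P\in\R^n$ and $L,\gam>0$, there is $R>0$ with the following property. Suppose that $|V|\le L$, $0<\ep\le1$, and $\psi$ is an $L$-Lipschitz supersolution of $H(P+D\psi)-V\ge\mu$ in $B_{R/\ep}$. Then
\[
-\ep u^\ep(0)\ge\mu-\gam-\ep\Big(\psi(0)-\inf_{B_{R/\ep}}\psi\Big).
\]
The dual statement holds for subsolutions.
\end{lem}

\begin{proof}
We may assume that $\inf\psi=0$. Let $M=L+\max_{|q|\le L}|H(P+q)|$, so that $|\ep u^\ep|\le M$ and $\mu\le M$. Choose $\eta>0$ such that $|H(p+q)-H(p)|\le\gam$ for $|p-P|\le L$ and $|q|\le\eta$. Set $R=1+2M/\eta$. The function
\[
\psi(x)+\eta\big(\sqrt{1+|x|^2}-1\big)-(\mu-\gam)/\ep
\]
is a supersolution of \eqref{de} in $B_{R/\ep}$ and is at least $M/\ep$ on the boundary. Therefore, it lies above $u^\ep$.
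\end{proof}

The next barrier is the cone used in \cite[Proposition 5.1]{GMT}, with the ball of slopes replaced by a general convex set.

\begin{lem}\label{lem:cone}
Let $V$ be a potential and let $C$ be a compact convex set containing $P$. Then
\[
\ol H{}^-_V(P)\ge\min\Big\{\min_{\partial C}H-\sup V,\ \min_CH-\inf V\Big\}.
\]
\end{lem}

\begin{proof}
Call the right-hand side $\mu$. For a typical $\om$ and $\gam>0$, choose $y$ with $V(y,\om)\le\inf V+\gam$, and set
\[
\psi(x)=\max_{p\in C}\,(p-P)\cdot(x-y)\ge0.
\]
Then $P+D^-\psi(y)=C$, and $P+D^-\psi(x)\subset\partial C$ for $x\ne y$. Thus, $H(P+D\psi)-V\ge\mu-\gam$ in $\R^n$. We apply Lemma \ref{lem:loc}, let $\ep\to0$, and then let $\gam\to0$.
\end{proof}

\subsection{Periodic potentials}

Let $\T^n=\R^n/\Z^n$. A continuous periodic function $V$ becomes a potential after a uniform random translation, and then $\ol H{}^\pm_V=\ol H_V$. We use the following standard facts (see \cite{LPV,Tr}). The periodic solutions of \eqref{e}, called \emph{correctors}, have a Lipschitz constant that depends only on $H$, $P$ and $\max|V|$. If $H(P+Dv)-V\le\mu$ has a periodic subsolution, then $\ol H_V(P)\le\mu$. The function $\ol H_V$ is non-increasing in $V$, is unchanged by dilations of $V$, and satisfies (A1$'$). Finally, the functions $\ol H_V$ with $|V|\le L$ are locally equicontinuous.

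\begin{lem}\label{lem:reit}
Let $V\in C(\T^n\times\T^n)$ and $V_N(x)=V(x,Nx)$. As the integer $N$ tends to infinity, $\ol H_{V_N}(P)$ tends to the unique constant $\mu$ for which
\[
\ol H_{V(x,\cdot)}(P+Dv)=\mu\qquad\text{in }\T^n
\]
has a solution.
\end{lem}

\begin{proof}
Fix $\ep>0$. By periodic homogenization \cite{LPV,Ev,Tr}, the solution of \eqref{de} with potential $V_N$ converges uniformly to the solution of $\ep v+\ol H_{V(x,\cdot)}(P+Dv)=0$. Comparison with correctors shows that, after multiplication by $-\ep$, these solutions are within $O(\ep)$ of $\ol H_{V_N}(P)$ and $\mu$, respectively, uniformly in $N$. We let $N\to\infty$ and then $\ep\to0$.
\end{proof}

\section{Layered Hamiltonians}\label{sec:suff}

We now prove that (iii) implies (i). We rely on the convex theory in the following form \cite{AS} (see also \cite{RT,So}). Let $g(x,p,\om)$ be stationary ergodic and convex in $p$. Assume that, uniformly in $\om$, it is coercive in $p$ uniformly in $x$, and bounded and uniformly continuous on each $\R^n\times B_r$. Then the solution of $\ep v^\ep+g(x,P+Dv^\ep,\om)=0$ almost surely satisfies
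\begin{equation}\label{convex}
\lim_{\ep\to0}\sup_{B_{R/\ep}}|\ep v^\ep+\ol g(P)|=0\qquad\text{for all }R>0,
\end{equation}
where the constant $\ol g(P)$ is given by
\begin{equation}\label{infsup}
\ol g(P)=\inf_w\,\esssup_{x\in\R^n}\,g(x,P+Dw(x),\om).
\end{equation}
The infimum runs over Lipschitz functions with $w(x)=o(|x|)$ at infinity.

The next lemma deals with a single layer. Its two devices, the reversal of the convex problem and the deformation of the potential, come from \cite{ATY1,QTY,Gao2}.

\begin{lem}\label{lem:layer}
Let $V$ be a potential with $\inf V=a$ and $\sup V=b$, and let $\del>0$. Let $G$ be continuous and quasi-convex on a convex body $K$, with
\[
G=b\ \text{ on }\partial K,\qquad\min_KG<a-\del,\qquad H=G\ \text{ in }\{G\ge a-\del\}.
\]
If $P\in K$ and $a<G(P)\le b-\del$, then $\ol H{}^-_V(P)\ge-\del$ or $\ol H{}^+_V(P)\le0$.
\end{lem}

\begin{proof}
Let $K_s=\{G\le s\}$. For $t\in[a,b]$, let $C_t$ be the convex body whose support function is the average of those of $K_s$ over $s\in[t-\del,t]$. Then $K_{t-\del}\subset C_t\subset K_t$, and $C_t$ depends continuously on $t$. Points where $G<t-\del$ are interior to $K_{t-\del}$, so
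\begin{equation}\label{onbdry}
t-\del\le H\le t\qquad\text{on }\partial C_t.
\end{equation}
A minimum point $p_0$ of $G$ is interior to $K_{a-\del}$. Let
\[
j(t,p)=\inf\{r>0:\ p-p_0\in r(C_t-p_0)\}.
\]
For $|\lam|\le b-a$, define
\[
V_\lam=\min\{b,\max\{a,V+\lam\}\},\qquad g_\lam(x,p,\om)=j(V_\lam(x,\om),p).
\]
The convex theory applies to $g_\lam$, and $\ol g_\lam(P)$ is continuous in $\lam$ by comparison. Its values at the endpoints are $j(a,P)>1$ and $j(b,P)\le1$. We fix $\lam$ with $\ol g_\lam(P)=1$.

Suppose that $\lam\ge0$, so that $V\le V_\lam$. Let $v^\ep$ solve $\ep v^\ep+g_\lam(x,P+Dv^\ep,\om)=0$. These functions are uniformly Lipschitz. By convexity, the equation holds with equality at every $q\in D^-v^\ep(x)$ \cite{BJ}; indeed, $q$ is a convex combination of limits of gradients. By \eqref{convex}, the distance from $P+q$ to $\partial C_{V_\lam(x,\om)}$ tends to zero uniformly for $x\in B_{R/\ep}$. Hence, \eqref{onbdry} gives
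\[
H(P+Dv^\ep)-V\ge-\del-o(1)\qquad\text{in }B_{R/\ep}.
\]
Also, $\ep\osc_{B_{R/\ep}}v^\ep\to0$ by \eqref{convex}. Lemma \ref{lem:loc} yields $\ol H{}^-_V(P)\ge-\del$.

Suppose instead that $\lam<0$, so that $V\ge V_\lam$. Let $w^\ep$ solve $\ep w^\ep+g_\lam(x,P-Dw^\ep,\om)=0$. Replacing $w$ by $-w$ in \eqref{infsup} shows that the effective constant of this convex problem is again $1$. Since $D^+(-w^\ep)=-D^-w^\ep$, the preceding argument shows that $-w^\ep$ is a subsolution of $H(P+Dv)-V\le o(1)$ in $B_{R/\ep}$. Lemma \ref{lem:loc} yields $\ol H{}^+_V(P)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}, {\rm(iii)}$\Rightarrow${\rm(i)}]
Suppose that $\ol H{}^-_V(P)<\ol H{}^+_V(P)$. After adding a constant to $V$, we find $\del>0$ such that
\[
\ol H{}^-_V(P)<-\del,\qquad\ol H{}^+_V(P)>\del.
\]
Set $a=\inf V$ and $b=\sup V$. By \eqref{triv}, $a+\del<H(P)<b-\del$. Let $D$ and $D'$ be the components of $\{H<b\}$ and $\{H>a\}$ that contain $P$, and let $K$ and $K'$ be their closed convex hulls.

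By (A1), $D$ is bounded. Let $G$ be given by (A3), and set $m=\min_KG<b$. The set $\{G=m\}$ is convex and lies in $\Int K$. By continuity, $H=m$ on its boundary. Moreover, $H=b$ on $\partial K$ and $H\ge m$ in $K$. Lemma \ref{lem:cone} gives $-\del>\min\{0,m-a\}$; that is, $m<a-\del$. If $G(P)>m$, then $G(P)=H(P)$, and Lemma \ref{lem:layer} gives a contradiction. Therefore, $G(P)=m$. The connected set $D'$ cannot meet the boundary of $\{G=m\}$, so
\[
K'\subset\{G=m\}\subset\Int K.
\]

In particular, $D'$ is bounded. The preceding argument used (A1) only to know that $D$ is bounded, so its dual applies to $D'$. It gives $K\subset\Int K'$, which is absurd.
\end{proof}

\section{Sparse perturbations of the potential}\label{sec:sparse}

Clearly, (i) implies (ii). The remaining sections prove that (ii) implies (iii).

\subsection{Two sets of slopes}

Let $F$ satisfy (A1$'$) and let $a<b$. We define $\cA=\cA(F;a,b)$ as the set of $P\in\R^n$ for which there is $\gam>0$ with the following property: for every $\eta>0$, some Lipschitz function $W:\T^n\to[a,b]$ satisfies
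\[
|\supp(W-a)|<\eta\qquad\text{and}\qquad\ol F_W(P)<-\gam.
\]
Here, $|\cdot|$ is the Lebesgue measure. The set $\cB=\cB(F;a,b)$ is defined in the same way by the conditions
\[
|\supp(b-W)|<\eta\qquad\text{and}\qquad\ol F_W(P)>\gam.
\]

\begin{lem}\label{lem:chord}
The sets $\cA$ and $\cB$ are open, and
\[
\{F<a\}\subset\cA\subset\{F<b\},\qquad\{F>b\}\subset\cB\subset\{F>a\}.
\]
A segment in $\{F<b\}$ with endpoints in $\cA$ lies in $\cA$. A segment in $\{F>a\}$ with endpoints in $\cB$ lies in $\cB$.
\end{lem}

\begin{proof}
By duality, it suffices to consider $\cA$. Openness follows from equicontinuity. The inclusions follow from the choice $W\equiv a$ and from $\ol F_W\ge F-b$.

Let $P$ be an inner point of a segment $[p_1,p_2]\subset\{F<b\}$ with $p_1,p_2\in\cA$. After turning the segment slightly about $P$, we have $p_1=P-\alpha k$ and $p_2=P+\beta k$ with $\alpha,\beta>0$ and $k\in\Z^n\setminus\{0\}$. Choose $\gam$ that works for both endpoints and satisfies $F\le b-\gam$ on the segment. Given $\eta>0$, let $W_1$ and $W_2$ be the corresponding functions.

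Take $f\in C^1(\T)$ such that $-\alpha\le f'\le\beta$, with $f'\in\{-\alpha,\beta\}$ outside two short intervals. Take a Lipschitz function $Z:\T\to[a,b]$ that equals $b$ on these intervals and satisfies $|\supp(Z-a)|<\eta$. Set
\[
W(x,y)=\max\{Z(k\cdot x),W_1(y),W_2(y)\},\qquad\phi(x)=f(k\cdot x).
\]
At each $x$, the point $P+D\phi(x)$ lies on the segment. Either it is an endpoint, or $W(x,\cdot)\equiv b$. In both cases, $\ol F_{W(x,\cdot)}(P+D\phi(x))\le-\gam$. By Lemma \ref{lem:reit}, for large $N$ the potential $W(x,Nx)$ has effective value less than $-\gam/2$ at $P$. The support of $W(x,Nx)-a$ has measure less than $3\eta$. Thus, $P\in\cA$.
\end{proof}

\subsection{Divergence}

As in \cite{Z1,FS}, we superpose thin structures of two competing kinds and give priority to the larger scale. In our construction, the structures are the periodic patterns supplied by $\cA$ and $\cB$, and they are placed on a periodic background.

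\begin{prop}\label{prop:div}
Let $U$ be Lipschitz on $\T^n$ and let $F=\ol H_U$. Suppose that $P\in\cA(F;a,b)\cap\cB(F;a,b)$. Then there are a Lipschitz potential $V$ with values in $[a+\min U,\,b+\max U]$, a number $\gam>0$, and a sequence $\ep_k\to0$ such that, almost surely,
\[
(-1)^k\ep_ku^{\ep_k}(0,\om)\ge\gam\qquad\text{for all large }k.
\]
\end{prop}

\begin{proof}
{\bf Step 1.} There are $\gam>0$ and Lipschitz functions $W_k:\T^n\to[a,b]$, $k\ge1$, with
\[
(-1)^k\,\ol F_{W_k}(P)<-3\gam,\qquad|S_k|<2^{-k}.
\]
Here, $S_k=\supp(W_k-a)$ for even $k$, and $S_k=\supp(b-W_k)$ for odd $k$. Potentials with values in $[a+\min U,b+\max U]$ are uniformly bounded, and the correctors of the periodic ones are uniformly Lipschitz. Let $R$ be given by Lemma \ref{lem:loc} and its dual for these bounds and this $\gam$.

Set $N_0=\ep_0=1$. Given $\ep_{k-1}$, choose an integer $N_k$ so large that
\begin{itemize}
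\item[-] $W_k(\cdot/N_k)$ is $1$-Lipschitz;
\item[-] the $R/(\ep_{k-1}N_k)$-neighborhood of $S_k$ has measure less than $2^{-k}$;
\item[-] the potential $V_k=U+W_k(\cdot/N_k)$ satisfies $(-1)^k\,\ol H_{V_k}(P)<-3\gam$.
\end{itemize}
The second requirement can be met because $S_k$ is compact. The third can be met by Lemma \ref{lem:reit}, because $V_k$ is a dilation of $U(N_kx)+W_k(x)$. Let $v_k$ be a corrector for $V_k$ at $P$, and choose $\ep_k<\ep_{k-1}/2$ with $\ep_k\osc v_k\le\gam$.

\smallskip\noindent{\bf Step 2.} Let $\Omega$ be the closure of the diagonal image of $\R^n$ in the compact group $\prod_{k\ge0}\R^n/N_k\Z^n$, and give $\Omega$ its Haar measure. The action of $\R^n$ by translations is ergodic because this image is dense. Each coordinate $\om_k$ is uniformly distributed, and $\om_k=\om_0$ modulo $\Z^n$. Define $Y_0\equiv a$ and
\[
Y_k(x,\om)=
\begin{cases}
\max\{Y_{k-1}(x,\om),\,W_k((x+\om_k)/N_k)\}&\text{for even }k,\\
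\min\{Y_{k-1}(x,\om),\,W_k((x+\om_k)/N_k)\}&\text{for odd }k.
\end{cases}
\]
These functions are stationary and $1$-Lipschitz, with values in $[a,b]$. Hence,
\[
V(x,\om)=U(x+\om_0)+\limsup_{k\to\infty}Y_k(x,\om)
\]
is a Lipschitz potential with values in the required interval.

\smallskip\noindent{\bf Step 3.} We have $Y_k=Y_{k-1}$ unless $(x+\om_k)/N_k\in S_k$. Thus, the probability that they differ somewhere in $B_{R/\ep_{k-1}}$ is less than $2^{-k}$. By the Borel--Cantelli lemma, almost surely and for all large $k$,
\[
V(x,\om)=U(x+\om_k)+Y_k(x,\om)\qquad\text{for }x\in B_{R/\ep_k}.
\]
For even $k$, it follows that $V\ge V_k(\cdot+\om_k)$ in this ball. Therefore, $v_k(\cdot+\om_k)$ is a subsolution of $H(P+Dv)-V\le-3\gam$ there, and Lemma \ref{lem:loc} gives $-\ep_ku^{\ep_k}(0,\om)\le-\gam$. For odd $k$, we have $V\le V_k(\cdot+\om_k)$, and the same lemma gives $-\ep_ku^{\ep_k}(0,\om)\ge\gam$.
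\end{proof}

Adding a constant to $V$ does not affect convergence. Consequently, (ii) implies that
\begin{equation}\label{disj}
\cA(\ol H_U;a,b)\cap\cB(\ol H_U;a,b)=\emptyset\qquad\text{if }\ \osc U+b-a\le\theta,
\end{equation}
for every Lipschitz function $U$ on $\T^n$.

\begin{rem}
Let $w$ solve $w_t+H(P+Dw)-V=0$ with $w(\cdot,0)=0$. Lemma \ref{lem:loc} also holds with $w(0,1/\ep)$ in place of $u^\ep(0)$: in its proof, replace $(\mu-\gam)/\ep$ by $(\mu-\gam)t$. Hence, for the potential just constructed, $w(0,t)/t$ almost surely has no limit as $t\to\infty$. The Cauchy problem therefore fails to homogenize as well.
\end{rem}

\section{Convexity of the wells}\label{sec:convex}

This section turns \eqref{disj} into a geometric statement.

\begin{prop}\label{prop:convex}
Let $n\ge3$ and let $F$ satisfy {\rm(A1$'$)}. Suppose that $\cA(F;a,b)$ and $\cB(F;a,b)$ are disjoint whenever $b-a$ is small enough. If $D$ is a bounded component of $\{F<c\}$, then $F=c$ on the boundary of $\conv D$.
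\end{prop}

For smooth $F$, there is a classical explanation. A point at which a level surface has curvatures of both signs lies in $\cA\cap\cB$ for suitable $a$ and $b$, and a closed hypersurface without such points is convex \cite{CL,Sa}. We need the proposition for effective Hamiltonians, however, and these may be irregular even when $H$ is smooth. We therefore show that the common boundary of $\cA$ and $\cB$ is a hypersurface that can take the place of a level surface.

We use Tietze's theorem, which says that a closed, connected, locally convex subset of $\R^n$ is convex (see \cite{Va}). We also need a special case of a theorem of van Heijenoort \cite{vH}. We include its proof because the convex side is not assumed to be the same at all points.

\begin{lem}\label{lem:vH}
Let $n\ge3$ and let $\Sigma\subset\R^n$ be nonempty, compact and connected. Suppose that, near each of its points, $\Sigma$ coincides with the boundary of an open convex set. Then $\Sigma$ is the boundary of a convex body.
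\end{lem}

\begin{proof}
The set $\Sigma$ is a closed Lipschitz hypersurface, so it has an inside and an outside. Near each point, at least one of them is convex. Call a point \emph{flat} if both are; then $\Sigma$ is a hyperplane near that point. The other points form two disjoint closed sets: $X$, where only the inside is locally convex, and $X'$, where only the outside is.

A component $Z$ of the set of flat points lies in a hyperplane. Near any point of $\ol Z$, this hyperplane supports the convex set that describes $\Sigma$, and $\ol Z$ coincides with the corresponding face. By Tietze's theorem, $\ol Z$ is a compact convex set of dimension $n-1\ge2$. Its relative boundary $\ol Z\setminus Z$ is connected, and hence lies in $X$ or in $X'$. We attach $Z$ to $X$ or to $X'$ accordingly.

This partitions $\Sigma$ into two sets, and both are open. Indeed, a point of $X$ has a connected neighborhood in $\Sigma$ that misses $X'$, and every flat component that meets this neighborhood has a boundary point in it. The same holds with $X$ and $X'$ exchanged. A point of $\Sigma$ of maximal norm belongs to $X$, so $X'$ is empty. Tietze's theorem now shows that the closure of the inside is convex.
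\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:convex}}]
Fix a compact connected set $\Gamma\subset D$. Choose $a$ and $b$ with $\max_\Gamma F<a<b<c$, so close to $c$ that $\cA\cap\cB=\emptyset$. The function $F$ has only countably many local extreme values, since each is its minimum or maximum over a ball with rational center and radius. We take $a$ and $b$ different from these values. Then Lemma \ref{lem:chord} gives
\begin{equation}\label{clos}
\{F\le a\}\subset\ol\cA\subset\{F\le b\},\qquad\{F\ge b\}\subset\ol\cB\subset\{F\ge a\}.
\end{equation}
The closed sets $\{F\le a\}$ and $\{F\ge b\}$ are disjoint, and one of them is compact. So there is $\rho>0$ such that every open ball $Q$ of radius $\rho$ misses one of them. By Lemma \ref{lem:chord}, for each such ball,
\begin{equation}\label{locconv}
\cA\cap Q\ \text{ is convex}\qquad\text{or}\qquad\cB\cap Q\ \text{ is convex}.
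\end{equation}

\smallskip\noindent{\bf Step 1.} We claim that $\ol\cA\cup\ol\cB=\R^n$. The complement $O$ of this union is bounded, by \eqref{clos}. If it is nonempty, choose $p\in O$ with
\[
|p|^2+\rho^2/4>\sup_{q\in O}|q|^2.
\]
Let $Q$ be the ball of radius $\rho$ about $p$. The two cases in \eqref{locconv} are symmetric, so suppose that $\cB\cap Q$ is convex. Since $p\notin\ol\cB$, some hyperplane through $p$ misses $\ol\cB\cap Q$. Because $n\ge3$, there is a unit vector $e$ parallel to this hyperplane and orthogonal to $p$.

The segment with endpoints $p\pm\rho e/2$ misses $\ol\cB$, and hence lies in $\{F<b\}$. Its endpoints are too far from the origin to belong to $O$, so they belong to $\ol\cA$. We approximate them by points of $\cA$ and apply Lemma \ref{lem:chord}. This gives $p\in\ol\cA$, a contradiction.

\smallskip\noindent{\bf Step 2.} Let $\Sigma=\ol\cA\cap\ol\cB$, which is a compact subset of $\{a\le F\le b\}$. If $\cB\cap Q$ is convex, then
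\[
\Sigma\cap Q=\partial\cB\cap Q.
\]
Indeed, $\Sigma\subset\partial\cB$ because $\cA$ and $\cB$ are disjoint and open. Conversely, by convexity, a point of $\partial\cB\cap Q$ is a limit of points outside $\ol\cB$, and these lie in $\ol\cA$ by Step 1. Likewise, $\Sigma\cap Q=\partial\cA\cap Q$ if $\cA\cap Q$ is convex. Thus, $\Sigma$ has finitely many components, and by Lemma \ref{lem:vH} each of them bounds a convex body.

\smallskip\noindent{\bf Step 3.} The complement of $\Sigma$ is the disjoint union of the open sets $\R^n\setminus\ol\cB$ and $\R^n\setminus\ol\cA$. The first contains $\Gamma$. Hence, the component $E$ of $\R^n\setminus\Sigma$ that contains $\Gamma$ lies in $\{F\le b\}$, and $\ol E\subset D$.

A point of $\ol E$ of maximal norm belongs to a component $\partial C$ of $\Sigma$, where $C$ is a convex body. Thin collars on the two sides of $\partial C$ are connected and miss $\Sigma$, so $E$ contains one of them. By maximality, it contains the inner one. Therefore, $E\subset C$ and $\partial C\subset\ol E$. We conclude that
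\[
\Gamma\subset C\subset\conv D,\qquad a\le F\le b\ \text{ on }\partial C.
\]
Finally, let $\Gamma$ exhaust $D$ and let $a\to c$. Then $\partial C$ converges to the boundary of $\conv D$ in the Hausdorff distance, and the result follows.
\end{proof}

\section{Thin tubes and the ordering of the layers}\label{sec:tubes}

Proposition \ref{prop:convex} with $F=H$ says nothing about the depths of the wells. To compare them, we apply it to suitable effective Hamiltonians.

\subsection{Thin tubes}

Write $x=(x',x_n)$. For $\kappa>0$ and $0<r<1/2$, set
\[
U_r(x)=-\kappa\big(1-{\rm dist}(x',\Z^{n-1})/r\big)_+,\qquad F_r=\ol H_{U_r}\ge H.
\]

\begin{lem}\label{lem:tube}
Let $n\ge3$, and let $C$ be a compact convex subset of a hyperplane $\{p_n=h\}$. Take its boundary and interior relative to this hyperplane.
\begin{itemize}
\item[(a)] On $C$, we have $F_r\ge\min\{\min_{\partial C}H,\ \min_CH+\kappa\}$.
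\item[(b)] If $z$ is an interior point of $C$, then
\[
\limsup_{r\to0}\,\max_{\partial C}F_r\le\max\Big\{\max_{\partial C}H,\ H(z)+\kappa\Big\}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Since $U_r$ does not depend on $x_n$, $F_r(\cdot,h)$ is the effective Hamiltonian of $H(\cdot,h)$ on $\T^{n-1}$. We therefore work in $\R^{n-1}$ and drop the last coordinate. Part (a) is Lemma \ref{lem:cone}.

Let $\mu$ be the right-hand side in (b). Fix $P\in\partial C$ and $\gam>0$. By equicontinuity, it suffices to show that $F_r(P)\le\mu+\gam$ for small $r$. Choose $\eta>0$ such that $H\le\mu+\gam$ within distance $2\eta$ of $\partial C$. Choose finitely many points $p_j\in\partial C$ whose convex hull contains $z$ in its interior.

Because $n-1\ge2$, the set $\partial C$ is connected. Hence, for a small $\rho>0$, there are smooth curves $\xi_j:\R\to\R^{n-1}$ that stay within distance $\eta$ of $\partial C$ and satisfy
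\[
|\xi_j'|\le\eta,\qquad\xi_j=p_j\ \text{ on }(-\infty,\log\rho],\qquad\xi_j=P\ \text{ on }[-1,\infty).
\]
The function $w_j(x)=\xi_j(\log|x|)\cdot x$, with $w_j(0)=0$, is smooth, and $|Dw_j(x)-\xi_j(\log|x|)|\le\eta$. Thus, $w=\max_jw_j$ is a subsolution of $H(Dw)\le\mu+\gam$.

For some $\beta>0$, we have $w(x)\ge z\cdot x+\beta|x|$ in $B_\rho$. Define
\[
v(x)=\max\{w(x),\,z\cdot x+\beta\rho/2\}\ \text{ in }B_\rho,\qquad v=w\ \text{ elsewhere}.
\]
Then $v=w$ outside $B_{\rho/2}$. Since $H(z)\le\mu$, the function $v$ is also a subsolution of $H(Dv)\le\mu+\gam$. Near the origin, $Dv=z$ and $H(Dv)+\kappa\le\mu$. Therefore, for small $r$,
\[
H(Dv)-U_r\le\mu+\gam\qquad\text{in }[-1/2,1/2]^{n-1}.
\]
The function $v-P\cdot x$ vanishes for $|x|\ge1/e$. Its periodic extension is a subsolution, which gives $F_r(P)\le\mu+\gam$.
\end{proof}

Part (b) shows how the separation of wells used in \cite[Section 5]{GMT} can break down in higher dimensions. The gradient of $v$ passes from $\partial C$ to $z$ by a jump, however large $H$ is in between.

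\subsection{Comparing nearby levels}

\begin{lem}\label{lem:step}
Let $n\ge3$ and assume {\rm(ii)}. Let $s<t<t^+\le s+\theta$, and let $K\subset K^+$ be convex bodies with $H=t$ on $\partial K$ and $H=t^+$ on $\partial K^+$. Suppose that $\Lambda=\{H\le s\}\cap K^+$ is nonempty and lies in $K$. Set $C=\conv\Lambda$. Then
\[
H\le t\ \text{ in }K\setminus C,\qquad H=s\ \text{ on }\partial C.
\]
\end{lem}

\begin{proof}
We begin with an observation. Let $F=\ol H_U$, where $U$ is Lipschitz and $\osc U<\theta$. Let $\Gamma\subset K^+$ be compact and connected, and let $I$ be a segment from a point of $\conv\Gamma$ to $\partial K^+$. Then
\begin{equation}\label{ring}
\min_{I\cup\partial K^+}F\le\max_\Gamma F.
\end{equation}
Otherwise, take $c$ strictly between the two sides. The component $D$ of $\{F<c\}$ that contains $\Gamma$ lies in $\Int K^+$, so $I$ meets the boundary of $\conv D$. There, $F=c$ by \eqref{disj} and Proposition \ref{prop:convex}. This contradicts the choice of $c$.

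\smallskip\noindent{\bf Step 1.} Suppose that $H(q)>t$ for some $q\in K\setminus C$. The function $\nu\mapsto\max_{p\in C}\nu\cdot(p-q)$ takes both signs on the unit sphere, so it vanishes somewhere. Since (ii) is invariant under rotations, we may assume that it vanishes at $e_n$. Then $\Lambda\subset\{p_n\le q_n\}$, and the hyperplane $\{p_n=q_n\}$ contains a point $z\in\Lambda\subset\Int K$.

Take $\kappa=t-s$ and $\Gamma=\partial K\cap\{p_n=q_n\}$. This set is connected, and $q\in\conv\Gamma$. Lemma \ref{lem:tube}(b) gives
\[
\limsup_{r\to0}\,\max_\Gamma F_r\le t.
\]

Let $I$ be the segment from $q$ to $\partial K^+$ in the direction $e_n$. We claim that $F_r\ge t+\sigma$ on $I\cup\partial K^+$, where $\sigma>0$ does not depend on $r$. On $\partial K^+$, and on a short initial piece of $I$ of length $\ell>0$, this follows from $F_r\ge H$. The compact set $K^+\cap\{p_n\ge q_n+\ell\}$ misses $\Lambda$, so the minimum of $H$ over it exceeds $s$. Lemma \ref{lem:tube}(a), applied to its horizontal sections, gives the claim on the rest of $I$. For small $r$, this contradicts \eqref{ring}. Hence, $H\le t$ in $K\setminus C$.

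\smallskip\noindent{\bf Step 2.} Since $C\subset\Int K$, continuity now gives $s\le H\le t$ on $\partial C$. Suppose that $\partial C\not\subset\Lambda$. Among the faces of $C$ that lie in $\partial C$ and are not contained in $\Lambda$, choose one, $E$, of least dimension. Extreme points of $C$ belong to $\Lambda$, so $\dim E\ge1$. The relative boundary $\Gamma$ of $E$ is a union of smaller faces, so $\Gamma\subset\Lambda$. Pick $q\in E\setminus\Lambda$, and let $\nu$ be the outer normal of a supporting hyperplane of $C$ that contains $E$.

If $\dim E\ge2$, then $\Gamma$ is connected. The segment from $q$ to $\partial K^+$ in the direction $\nu$ misses $\Lambda$. This contradicts \eqref{ring} with $F=H$.

If $\dim E=1$, use $n\ge3$ to choose a unit vector $e$ that is orthogonal to $\nu$ and not parallel to $E$. Since $E$ is a face, one of the rays from $q$ in the directions $\pm e$ meets $C$ only at $q$. We may assume that its direction is $e$. For small $\sigma>0$, the ray in the direction $e-\sigma\nu$ still misses the compact set $\Lambda$. The opposite ray misses $\Lambda$ because it lies beyond the supporting hyperplane. Thus, $q$ lies on a chord $I$ of $K^+$ along which $H>s$.

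Choose $a$ and $b$ with $s<a<\min_IH\le t<b<t^+$. The segment $E$ lies in $\{H<b\}$ and has endpoints in $\{H<a\}$. The segment $I$ lies in $\{H>a\}$ and has endpoints in $\{H>b\}$. By Lemma \ref{lem:chord}, $q\in\cA(H;a,b)\cap\cB(H;a,b)$. This contradicts \eqref{disj} with $U=0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}, {\rm(ii)}$\Rightarrow${\rm(iii)}]
By duality, it suffices to verify (A3) for $F=H$ under (A1$'$). Let $D$ be a bounded component of $\{H<c\}$, and let $K$ be its closed convex hull. Then $\Int K=\conv D$. By \eqref{disj} and Proposition \ref{prop:convex}, $H=c$ on $\partial K$. Set $m=\min_KH$ and
\[
K_s=\conv\big(\{H\le s\}\cap K\big)\qquad\text{for }m\le s\le c.
\]
In particular, $K_c=K$. We claim that
\begin{equation}\label{levels}
H=s\ \text{ on }\partial K_s\qquad\text{for all }s\in[m,c].
\end{equation}

First, suppose that $c-\theta\le s<c$. The set $\{H\le s\}\cap K$ is a compact subset of $\conv D$, so it lies in the convex hull of a compact connected set $\Gamma\subset D$. Take $t\in(s,c)$ with $t>\max_\Gamma H$. Let $K'$ be the closed convex hull of the component of $\{H<t\}$ that contains $\Gamma$. By Proposition \ref{prop:convex}, $H=t$ on $\partial K'$. Lemma \ref{lem:step}, applied to $K'\subset K$, gives \eqref{levels} for this $s$. For $s<c-\theta$, we descend in steps of length $\theta/2$, applying the same lemma to $K_{s+\theta/2}\subset K_{s+\theta}$. This proves \eqref{levels}.

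It follows that $K_s\subset\Int K_t$ for $s<t$. Therefore,
\[
G(p)=\inf\{s\in[m,c]:\ p\in K_s\}
\]
is continuous and quasi-convex on $K$. It satisfies $G\le H$ and $\min G=m$. Since $\bigcup_{s<c}K_s=\Int K$, we have $\{G=c\}=\partial K$, where $G=H$.

Finally, suppose that $m<G(p)<c$. Take $s<G(p)<t<t^+$ in $(m,c)$ with $t^+-s\le\theta$. Then $p\in K_t\setminus K_s$, and Lemma \ref{lem:step}, applied to $K_t\subset K_{t^+}$, gives $H(p)\le t$. Letting $t$ decrease to $G(p)$, we obtain $H(p)=G(p)$. Thus, (A3) holds.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor:qc}}]
If $H$ is quasi-convex, its strict superlevel sets have no bounded components, and (A3) holds with $G=H$. Conversely, let $H$ be layered. Take any ball that contains all minimum points of $H$. For large $c$, it lies in one component of $\{H<c\}$. Let $K$ and $G$ be given by (A3), and let $m=\min_KG$. Then $H=m$ on the boundary of $\{G=m\}$, and $m=\min H$. The set $\{H>m\}$ is connected and unbounded, and it misses this boundary. Hence, it misses $\{G=m\}$, so $H=G$ throughout $K$. Since the ball can be arbitrarily large, $H$ is quasi-convex.
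\end{proof}

\end{document}
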